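\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\A}{\mathfrak A}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\ggamma}{\boldsymbol{\gamma}}
\newcommand{\eeta}{\boldsymbol{\eta}}
\newcommand{\NA}{\overline{\rm NA}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
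\newtheorem{question}[theorem]{Question}

\begin{document}
\title[The K\"ahler MMP for foliations]{On the K\"ahler MMP and the transcendental base-point-free theorem for foliations of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the minimal model program and the transcendental base-point-free theorem of Hacon and Xie from $K_X+B+\bbeta_X$ to $tK_\FF+(1-t)K_X+B+\bbeta_X$, where $\FF$ is a holomorphic foliation of any rank on a compact K\"ahler variety of any dimension. When this class is rational and $t<1$, we prove termination with scaling without any bigness assumption.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We show that the K\"ahler minimal model program of Hacon and Xie \cite{HX26} holds in the presence of an arbitrary holomorphic foliation $\FF$, and that for rational classes it needs no bigness hypothesis. We work with adjoint foliated structures $\A=(X,\FF,B+\bbeta,t)$, whose canonical class is
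\[K_\A=tK_\FF+(1-t)K_X+B+\bbeta_X\in H^{1,1}_{\rm BC}(X).\]

\begin{theorem}\label{t-main}
Let $\A=(X,\FF,B+\bbeta,t)$ be a compact K\"ahler, uniformly klt adjoint foliated structure, where $0\le t<1$.
\begin{enumerate}
\item If $K_\A$ is not pseudo-effective, then $\A$ has a Mori fiber space.
\item If $K_\A$ is pseudo-effective and $B+\bbeta_X$ is modified big, or if $K_\A$ is big, then $\A$ has a good log terminal model.
\item If $K_\A$ is pseudo-effective and lies in $H^2(X,\Q)$, then $\A$ has a log terminal model.
\end{enumerate}
\end{theorem}

There is no condition on the rank or the leaves of $\FF$. Even integrability is never used. \emph{Uniformly klt} means that the log discrepancies of $\A$ are bounded below by a positive multiple of those of a smooth model (Definition \ref{d-afs}). This is the usual klt condition when $t=0$, and whenever $\FF$ has a log resolution. It also holds for $(X,\FF,0,t)$, for every $t<1$, if $X$ is klt and $\FF$ is log canonical.

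For $t=0$, parts (1) and (2) are \cite[Theorem 1.1]{HX26}, the K\"ahler version of \cite{BCHM10}, and we use this case in the proof. For $t=0$, $\bbeta=0$ and $B$ rational, part (3) is due to Hacon and Wang \cite{HW26}, following the projective case \cite{OAI26}. See \cite{HL26} for conditional results on lc pairs. Part (3) includes \cite[Conjecture 1.14]{HX26} for gklt pairs with rational log canonical class. For $t>0$, the closest results in the literature concern projective varieties. They treat surfaces \cite{SS23}, algebraically integrable foliations \cite{CHL24,CHL25}, corank one foliations on threefolds \cite{MV26}, and smooth corank one foliations \cite{CS26}.

Theorem \ref{t-main} follows from the next two results, which generalize \cite[Theorem 1.4]{HX26} and the termination with K\"ahler scaling of \cite{HX26,HW26}.

\begin{theorem}[Transcendental base-point-free theorem]\label{t-bpf}
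Let $\A$ be as in Theorem \ref{t-main}. Then $X$ is of klt type. If $K_\A$ is nef, and either $B+\bbeta_X$ is modified big or $K_\A$ is big, then $K_\A$ is semiample: it is the pull-back of a K\"ahler class by a Moishezon contraction $X\to Z$.
\end{theorem}

\begin{theorem}[MMP with scaling]\label{t-scaling}
Let $\A$ be as in Theorem \ref{t-main}, with $X$ strongly $\Q$-factorial, and let $\omega$ be a K\"ahler class such that $K_\A+\omega$ is nef. Then the $K_\A$-MMP with scaling of $\omega$ can be run. In each of the three cases of Theorem \ref{t-main}, every such MMP terminates.
\end{theorem}

By perturbation we also reach log canonical singularities and the value $t=1$, that is, the class $K_\FF+B+\bbeta_X$.

\begin{theorem}[The log canonical case]\label{t-lc}
Let $\A=(X,\FF,B+\bbeta,t)$ be a compact K\"ahler lc adjoint foliated structure, where $0\le t\le1$ and $X$ is of klt type. Let $\omega$ be a K\"ahler class.
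\begin{enumerate}
\item We have $\NA(X)=\NA(X)_{K_\A\ge0}+\sum\R^+[C_i]$, where the $C_i$ are rational curves with $0<-K_\A\cdot C_i\le2\dim X$. Only finitely many of these rays are $(K_\A+\omega)$-negative.
\item If $K_\A+\omega$ is nef, then it is semiample.
\item If $X$ is strongly $\Q$-factorial, then every $K_\A$-negative extremal ray can be contracted, and $K_\A$-flips exist. The output of a birational step is K\"ahler, strongly $\Q$-factorial and of klt type.
\item If $K_\A+\omega$ is pseudo-effective, then it has a good log terminal model. If $K_\A$ is not pseudo-effective, then $\A$ has a Mori fiber space.
\end{enumerate}
\end{theorem}

The class $\omega$ cannot be omitted in (2), even if $K_\FF$ is nef and big on a surface \cite{McQ08}. The model in Theorem \ref{t-main}(3) need not be good, since abundance fails for generalized pairs (see \cite[\S1.3]{HX26}).

\subsection{The structure of the proof}
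The main new ingredient is an estimate for twisted holomorphic forms. Let $E$ be a prime divisor over a manifold. We write $\sigma_E(D)$ for the minimal multiplicity of a big class $D$ along $E$, and $v_E(\theta)$ for the vanishing order along $E$ of a form $\theta$, viewed as a logarithmic form.

\begin{theorem}\label{t-forms}
Let $Y$ be a compact K\"ahler manifold and $\Delta=\Delta^+-\Delta^-$ an $\R$-divisor with simple normal crossings support and coefficients $<1$. Let $\gamma$ be a nef class such that $\alpha=K_Y+\Delta+\gamma$ is nef. Let $N$ be a line bundle and $0\ne\theta\in H^0(Y,\Omega^q_Y\otimes N)$. Then for every K\"ahler class $\omega$, the class $D=N+\alpha+\Delta^-+\omega$ is big, and
\begin{equation}\label{e-forms}
\sigma_E(D)\le v_E(\theta)+\ord_E(\Delta^-)\qquad\text{for every prime divisor $E$ over $Y$.}
\end{equation}
\end{theorem}

This allows us to trade the foliation for an ordinary generalized boundary, at the cost of rescaling the class.

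\begin{theorem}[Comparison theorem]\label{t-comp}
Let $\A$ be as in Theorem \ref{t-main}, with $K_\A$ nef. Assume that $\bbeta=\bbeta'+\eeta$, where $\bbeta'$ and $\eeta$ are nef b-classes and $B+\bbeta'_X$ is modified big. Then there is a gklt pair $(X,\Delta+\ggamma+\eeta)$, with $\ggamma$ nef and big, such that
\[K_X+\Delta+\ggamma_X+\eeta_X\equiv\frac1{1-t}K_\A,\]
and whose log discrepancies are at least half of those of $\A$.
\end{theorem}

The implications are as follows.
\begin{itemize}
\item The results of \cite{HX26} and the transcendental Morse inequality \cite{Tos26} imply Theorem \ref{t-forms} (Section \ref{s-forms}).
\item Theorem \ref{t-forms} implies Theorems \ref{t-comp} and \ref{t-bpf} (Section \ref{s-bpf}).
\item Theorem \ref{t-comp} implies Theorem \ref{t-scaling} (Section \ref{s-mmp}). Results of \cite{HW26,OAI26} are needed only for case (3).
\item Theorems \ref{t-main} and \ref{t-lc} are deduced in Section \ref{s-app}.
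\end{itemize}

\subsection{Sketch of the proof}
The usual induction on the dimension is not available. Resolution of singularities is unknown for foliations in general, and adjunction to an invariant divisor need not preserve log canonicity (see \cite{MV26}).

To explain Theorem \ref{t-forms}, take $\Delta=0$. Suppose that $D$ contains a K\"ahler metric $g$ with $\Ric g=\gamma-\alpha\ge-\alpha$, whose potential $\varphi$ has minimal singularities. By the Bochner formula, the Laplacian of $\log|\theta|_g^2-\varphi$ is at least $-n$. So this function should be bounded above, which says that $\varphi$ is no more singular than $\theta$. To make this rigorous we use smooth metrics on Fujita approximations of $D$. The Bochner inequality then acquires an error term along divisors, and we use the minimal model program to choose approximations for which its mass tends to zero. A De Giorgi iteration gives the upper bound outside sets of small measure, and this suffices.

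The use of Yau's theorem and the Bochner formula to prove positivity of quotients of the cotangent bundle goes back to Enoki \cite{Eno88}; see also \cite{Gue16}. Auxiliary Monge--Amp\`ere equations are used to bound subharmonic functions in \cite{GPSS24}.

For Theorem \ref{t-comp}, let $N=K_\FF-K_X$ and let $\theta$ be the $N$-valued form that defines $\FF$. If $\xi$ is the nef log canonical class of a gklt pair, then
\[K_\A+t\xi=K_X+B+\bbeta_X+t(N+\xi).\]
By Theorem \ref{t-forms}, the last term is a generalized boundary with multiplicities at most $t\,v_E(\theta)$. This is exactly the contribution of $\FF$ to the discrepancies of $\A$. Hence $K_\A+t\xi$ is again the class of a gklt pair. The map $\xi\mapsto K_\A+t\xi$ is a contraction with fixed point $K_\A/(1-t)$, and we iterate it.

It follows that the $K_\A$-MMP with scaling is a concatenation of programs for gklt pairs, each of which lowers the scaling number by a fixed factor. This settles the big case. In the non big case, the uniform discrepancy bound of Theorem \ref{t-comp} allows us to apply the method of \cite{OAI26,HW26}.

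\subsection{Open problems}
Theorem \ref{t-main} does not treat irrational pseudo-effective classes in the absence of bigness. Our arguments also leave the following two questions open.

\begin{question}
Is every klt adjoint foliated structure with $t<1$ uniformly klt?
\end{question}

\begin{question}
In Theorem \ref{t-lc}, assume that $t=1$ and that $K_\A$ is rational and pseudo-effective. Does $\A$ have a log terminal model?
\end{question}

\section{Preliminaries}
We use the terminology of \cite{HX26}. Unless stated otherwise, varieties are normal, compact and K\"ahler, of dimension $n$. A \emph{resolution} is a projective bimeromorphic morphism from a manifold. We identify divisors and line bundles with their classes, and we often omit pull-backs. If $Y$ is smooth (or $\Q$-Gorenstein) and $E$ is a prime divisor over $Y$, then $A_Y(E)$ denotes its log discrepancy. Since log canonical thresholds are positive, for every $\R$-divisor $G$ on a manifold $Y$ there is a constant $C$ such that
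\begin{equation}\label{e-lct}
|\ord_E(G)|\le C\,A_Y(E)\qquad\text{for all }E.
\end{equation}
In particular, for two smooth models $Y$ and $Y'$, the ratio $A_Y/A_{Y'}$ is bounded.

\subsection{Big classes}
Let $Y$ be a manifold. We normalize $dd^c$ so that $dd^c\log|z|^2=[z=0]$. For a closed positive $(1,1)$-current $T$, we let $\ord_E(T)$ be the generic Lelong number along $E$ of the pull-back of $T$. For a big class $D$ we put $\sigma_E(D)=\min_{T\in D}\ord_E(T)$. If $\chi\in D$ is a smooth form and $\varphi_{\min}$ is the largest nonpositive $\chi$-psh function, then $\chi+dd^c\varphi_{\min}$ attains this minimum for every $E$. We have $\sigma_E(D)=0$ if $D$ is nef and big \cite{Bou04}. If $D$ is pulled back by a resolution $Y\to X$ and $F\ge0$ is exceptional over $X$, then the positive currents in $D+F$ are obtained from those in $D$ by adding $[F]$ (cf. \cite[Lemma A.5]{DHY23}). Thus
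\begin{equation}\label{e-exc}
\sigma_E(D+F)=\sigma_E(D)+\ord_E(F),\qquad\vol(D+F)=\vol(D).
\end{equation}

The volume is continuous, and it is positive exactly on the big cone. On a suitable resolution, a big class $D$ is the sum of an effective $\R$-divisor and a K\"ahler class whose volume is arbitrarily close to $\vol(D)$ \cite{Bou02}. Nef classes $P,Q$ satisfy the Khovanskii--Teissier inequality $P^{n-1}\cdot Q\ge(P^n)^{(n-1)/n}(Q^n)^{1/n}$.

\begin{theorem}[Transcendental Morse inequality \cite{Tos26}]\label{t-morse}
If $P$ and $Q$ are nef classes on a compact K\"ahler manifold, then $\vol(P-Q)\ge P^n-nP^{n-1}\cdot Q$.
\end{theorem}

\subsection{Adjoint foliated structures}
Let $0\ne\theta\in H^0(Y,\Omega^q_Y\otimes N)$, and let $E$ be a prime divisor on a resolution $\pi:Y'\to Y$. We define $v_E(\theta)$ to be the vanishing order of $\pi^*\theta$, as a section of $\Omega^q_{Y'}(\log E)\otimes\pi^*N$, at a general point of $E$.

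By a \emph{foliation} on $X$ we mean any saturated subsheaf $\FF\subset T_X$. Let $q$ be its corank. On a resolution $Y$ it induces a foliation $\FF_Y$, a line bundle $N_Y=\det(T_Y/\FF_Y)=K_{\FF_Y}-K_Y$, and a form $\theta_Y\in H^0(Y,\Omega_Y^q\otimes N_Y)$ without divisorial zeros. For a prime divisor $E\subset Y$, we have $v_E(\theta_Y)=1$ if $E$ is invariant and $v_E(\theta_Y)=0$ otherwise. A \emph{nef b-class} is a nef class on some resolution, together with its pull-backs. The following is the K\"ahler version of the notion studied in \cite{SS23,CHL24}.

\begin{definition}\label{d-afs}
An \emph{adjoint foliated structure} $\A=(X,\FF,B+\bbeta,t)$ consists of a foliation $\FF$ on $X$, a number $t\in[0,1]$, and, on some resolution $\nu:Y\to X$, a nef class $\bbeta_Y$ and an $\R$-divisor $B_Y$ with $B=\nu_*B_Y\ge0$, such that
\[K_Y+tN_Y+B_Y+\bbeta_Y\equiv\nu^*K_\A\qquad\text{for some }K_\A\in H^{1,1}_{\rm BC}(X).\]
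On a higher resolution $\pi:Y'\to Y$ the same relation holds with $B_{Y'}=\pi^*B_Y-K_{Y'/Y}+tZ$, where $Z$ is the zero divisor of $\pi^*\theta_Y$. The \emph{log discrepancy} of a prime divisor $E\subset Y'$ is $1-t-\mult_EB_{Y'}$ if $E$ is invariant, and $1-\mult_EB_{Y'}$ otherwise. In both cases it equals
\begin{equation}\label{e-disc}
A_\A(E)=A_Y(E)-\ord_E(B_Y)-t\,v_E(\theta_Y).
\end{equation}
We say that $\A$ is \emph{lc} if $A_\A\ge0$, \emph{klt} if $A_\A>0$, and \emph{uniformly klt} if $t<1$ and $A_\A\ge\epsilon A_Y$ for some $\epsilon>0$. We say that $B+\bbeta_X$ is \emph{modified big} if $B_Y+\bbeta_Y+F$ is big for some $\nu$-exceptional $\R$-divisor $F$ (cf. \cite[Lemma 2.10]{HX26}). None of these notions depends on $Y$.
\end{definition}

For $t=0$ we recover generalized pairs. We say that $X$ is \emph{of klt type} if it carries a gklt pair. If $\omega$ is a K\"ahler class on $X$, then $\A+\omega$ denotes the structure with nef part $\bbeta+\overline\omega$. It has the same log discrepancies as $\A$.

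Let $\phi:X\dashrightarrow X'$ be a $K_\A$-non-positive birational contraction. Thus $K_\A\equiv\phi_*K_\A+G$ on a common resolution $Y$, where $G\ge0$ is exceptional over $X'$. The divisor $B_Y-G$ defines a structure $\phi_*\A$ on $X'$ with canonical class $\phi_*K_\A$, and
\begin{equation}\label{e-push}
A_{\phi_*\A}(E)=A_\A(E)+\ord_E(G)\ge A_\A(E).
\end{equation}
So being lc, being uniformly klt, and modified bigness are preserved. Suppose that $\phi$ is $K_\A$-negative and $X'$ is strongly $\Q$-factorial. Then $\phi$ is a \emph{(good) log terminal model} if $\phi_*K_\A$ is nef (semiample). It is a \emph{Mori fiber space} if $X'$ has a $\phi_*K_\A$-negative extremal contraction onto a variety of smaller dimension. These notions depend only on the ray spanned by $K_\A$.

\begin{lemma}\label{l-unif}
\begin{enumerate}
\item Let $\A$ be klt with $t<1$. Suppose that on some resolution $Y$ there is a simple normal crossings divisor $S=\sum S_i\supset{\rm Supp}\,B_Y$ such that $\mathfrak B=(Y,\FF_Y,S',1)$ is lc, where $S'$ is the non-invariant part of $S$. Then $\A$ is uniformly klt.
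\item Let $\A$ be lc, $X$ of klt type, and $\omega$ a K\"ahler class. Then $K_\A+\omega=K_{\A'}$ for a uniformly klt structure $\A'$ on $X$ whose nef part is big.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Compare $A_\A=(1-t)A_{Y,S}+tA_{\mathfrak B}+\sum A_\A(S_i)\ord(S_i)$ with $A_Y=A_{Y,S}+\sum\ord(S_i)$.

(2) Let $\mathfrak B$ be a gklt pair on $X$, viewed as a structure with parameter $0$. The convex combination $(1-\epsilon)\A+\epsilon\mathfrak B$ has parameter $(1-\epsilon)t<1$ and log discrepancies at least $\epsilon A_{\mathfrak B}$. Add to it the class $\omega+\epsilon(K_\A-K_{\mathfrak B})$, which is K\"ahler for $0<\epsilon\ll1$.
\end{proof}

\begin{lemma}\label{l-pert}
Let $\A$ be uniformly klt.
\begin{enumerate}
\item Let $\bbeta=\bbeta'+\eeta$ be as in Theorem \ref{t-comp}. Then there is a structure $\A'$ with the same $X$, $\FF$, $t$ and canonical class, such that $A_{\A'}\ge\frac12A_\A$, and whose nef part on some resolution $Y$ is the sum of $\eeta_Y$ and a K\"ahler class.
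\item If $K_\A$ is big, then a positive multiple of $K_\A$ is the canonical class of a uniformly klt structure whose nef part is big.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a high resolution write $B_Y+\bbeta'_Y+F\equiv G+\omega_Y$, with $F$ exceptional over $X$, $G\ge0$ and $\omega_Y$ K\"ahler. Replace $B_Y$ by $(1-\epsilon)B_Y+\epsilon(G-F)$ and $\bbeta'_Y$ by $(1-\epsilon)\bbeta'_Y+\epsilon\omega_Y$. By \eqref{e-lct}, the log discrepancies change by at most $C\epsilon A_Y$, which is at most $\frac12A_\A$ for $\epsilon\ll1$.

(2) Write $K_\A\equiv G+\omega_Y$ in the same way, and use $B_Y+\epsilon G$ and $\bbeta_Y+\epsilon\omega_Y$.
\end{proof}

\subsection{The MMP for gklt pairs}
\begin{theorem}[{\cite[Theorems 1.1--1.5 and 5.16, Corollary 2.29, Proposition 4.3]{HX26}}]\label{t-HX}
Let $(X,\Delta+\ggamma)$ be a compact K\"ahler gklt pair and $\xi=K_X+\Delta+\ggamma_X$.
\begin{enumerate}
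\item $X$ has rational singularities and a small projective strongly $\Q$-factorial modification.
\item $\NA(X)=\NA(X)_{\xi\ge0}+\sum\R^+[C_i]$ for rational curves with $0<-\xi\cdot C_i\le2n$. The sum is finite if $\Delta+\ggamma_X$ is big.
\item If $\xi$ is nef and $\Delta+\ggamma_X$ is modified big, then $\xi$ is the pull-back of a K\"ahler class by a Moishezon contraction. If $\xi$ is big, then it has a log terminal model.
\item If $X$ is strongly $\Q$-factorial, then every $\xi$-negative extremal ray $R$ has a Moishezon contraction $f:X\to Z$, and $R^\perp=f^*H^{1,1}_{\rm BC}(Z)$. If $f$ is small, its flip exists. The output of a birational step is a strongly $\Q$-factorial K\"ahler gklt pair, and all classes push forward to it.
\item Let $X$ be strongly $\Q$-factorial and $\Delta+\ggamma_X$ big. Let $(X,\Delta+\ggamma+\eeta)$ be gklt, with $\eeta_X$ modified K\"ahler and $\xi+\eeta_X$ nef. Then every $\xi$-MMP with scaling of $\eeta_X$ terminates.
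\end{enumerate}
\end{theorem}

\subsection{Monge--Amp\`ere equations}
Let $(V,m)$ be a compact K\"ahler manifold. For a probability measure $\mu$ with density in $L^p$, $p>1$, let $\varphi_\mu$ be the unique bounded $m$-psh function with $(m+dd^c\varphi_\mu)^n=(\int m^n)\mu$ and $\sup\varphi_\mu=0$.

\begin{theorem}\label{t-MA}
\begin{enumerate}
\item \cite{Yau78} If $\mu$ is a smooth volume form, then $m+dd^c\varphi_\mu$ is a K\"ahler form.
\item \cite{Kol03} On a set of densities bounded in $L^p$, the map $\mu\mapsto\varphi_\mu$ is uniformly continuous from $L^1$ to $L^\infty$.
\item \cite[Theorem A]{DGG23} Suppose that $a>0$ and $\int e^{-a\varphi}d\mu\le C_1$ for all $m$-psh $\varphi$ with $\sup\varphi=0$. If $F\mu$ is a probability measure and $\int F^2d\mu\le C_2$, then $\varphi_{F\mu}\ge-C$, where $C$ depends only on $n,a,C_1,C_2$.
\end{enumerate}
\end{theorem}

\subsection{Multiplier ideals and Cartier indices}
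The next two results are used only in \S\ref{ss-nonbig}.

\begin{theorem}[{\cite[Proposition 2.3]{HW26}}]\label{t-dcc}
Let $u_1\ge u_2\ge\cdots$ be quasi-psh functions on a compact K\"ahler manifold $(Y,\omega_Y)$, with $dd^cu_i\ge-C\omega_Y$ for a fixed $C$. For every $s>0$, the multiplier ideals $\mathcal J(su_i)$ are eventually constant.
\end{theorem}

An \emph{integral valuation} is a valuation $v=c\ord_E$ with $c\in\Z_{>0}$. Functions of $E$, such as $A_Y$, are extended to such $v$ by homogeneity. Let $v$ be centered at $x$, and let $L$ be a rank one reflexive sheaf with $L\cong\OO(G)$ near $x$, where $G$ is $\Q$-Cartier. Then $v(L):=v(G)$ is well defined in $\Q/\Z$.

\begin{theorem}[{\cite[Theorem 3.1]{OAI26}, \cite[\S\S4--5]{HW26}}]\label{t-index}
Let $x_j\in X_j$ be points on $\Q$-Gorenstein klt varieties of a fixed dimension $n\ge2$. Let $L_j$ be a rank one reflexive sheaf of finite Cartier index $r_j$ at $x_j$, and let $a_j\in\frac1{r_j}\Z$. After passing to a subsequence, there are a constant $C$, an integer $\ell\ne0$, and integral valuations $v_j$ centered at $x_j$ such that
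\[A_{X_j}(v_j)\le C\qquad\text{and}\qquad v_j(L_j)\equiv\ell a_j\pmod\Z.\]
\end{theorem}

The references formulate this for finite order automorphisms of Gorenstein klt germs. The form above is the one applied in \cite[\S1.1, \S5]{HW26}. It is obtained on the simultaneous index one cover of $K_{X_j}$ and $L_j$, from a deck transformation that multiplies a generator of $L_j$ by $\exp(2\pi\sqrt{-1}a_j)$.

\section{Twisted forms and minimal multiplicities}\label{s-forms}
In this section we prove Theorem \ref{t-forms}.

\subsection{Fujita approximations}
We need approximations whose K\"ahler part is almost orthogonal both to the fixed part and to the relative canonical divisor. The first condition is the orthogonality estimate of \cite{BDPP13}. The second was introduced by Li \cite{Li21}; see \cite{Tru26} for the transcendental setting. We give a short construction using the minimal model program.

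\begin{proposition}\label{p-fujita}
Let $D$ be a big class and $\Delta$ an $\R$-divisor on a compact K\"ahler manifold $Y$. There are resolutions $p_j:V_j\to Y$ and decompositions $p_j^*D\equiv M_j+Z_j$, with $M_j$ K\"ahler and $Z_j\ge0$, such that
\[M_j^n\to\vol(D)\qquad\text{and}\qquad M_j^{n-1}\cdot(Z_j+K_{V_j/Y})\to0.\]
Moreover $Z_j$, $K_{V_j/Y}$ and $p_j^{-1}({\rm Supp}\,\Delta)$ are supported on one simple normal crossings divisor.
\end{proposition}
\begin{proof}
Fix a K\"ahler class $H$ such that $H-K_Y$ and $H\pm D$ are K\"ahler. For small $\delta>0$, choose a resolution $W\to Y$ on which $D-\delta H\equiv M_0+Z_0$, with $M_0$ K\"ahler, $Z_0\ge0$, and
\[y:=M_0^n\ge\vol(D-\delta H)-\delta^2.\]
The big class $M_0+\delta H+\delta K_{W/Y}$ equals $\delta(K_W+\gamma')$, where $\gamma'=\delta^{-1}M_0+H-K_Y$ is K\"ahler on $W$. By Theorem \ref{t-HX}(3) it has a log terminal model $W'$. On a common resolution $V$ we have
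\[M_0+\delta H+\delta K_{W/Y}\equiv P+F,\]
where $P$ is the pull-back of a nef class on $W'$, and $F\ge0$ is exceptional over $W'$. The divisor $K_{V/W}$ is also exceptional over $W'$, so $P^{n-1}\cdot F=P^{n-1}\cdot K_{V/W}=0$. By \eqref{e-exc}, $x:=P^n\ge y$.

We have $D\equiv P+Z$, where $Z=F+Z_0-\delta K_{W/Y}$. Since $-Z$ is nef over $Y$ and the push-forward of $Z$ to $Y$ is effective, $Z\ge0$ by the negativity lemma. Hence $x\le\vol(D)$, and so $x,y\to\vol(D)$ as $\delta\to0$. As $H-P$ is pseudo-effective, all intersection numbers of $P$, $H$ and $D$ are bounded independently of $\delta$.

Put $h=P^{n-1}\cdot H$. Theorem \ref{t-morse} gives
\[x-n\delta h\le\vol(P-\delta H)\le\vol(D-\delta H)\le y+\delta^2,\]
so $0\le x-y\le n\delta h+\delta^2$. By the Khovanskii--Teissier inequality,
\begin{align*}
\delta P^{n-1}\cdot K_{V/Y}&=x-P^{n-1}\cdot M_0-\delta h\le x-x^{(n-1)/n}y^{1/n}-\delta h\\
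&=\frac{x-y}n-\delta h+O(\delta^2)\le O(\delta^2).
\end{align*}
Thus $P^{n-1}\cdot K_{V/Y}\to0$. Next, for $0<s<1$ we have $P+sZ\equiv\bigl((1-s)P+s(D+H)\bigr)-sH$. By Theorem \ref{t-morse} again,
\[\vol(D)\ge\vol(P+sZ)\ge x+nsP^{n-1}\cdot Z-Cs^2,\]
with $C$ independent of $s$ and $\delta$. Letting $\delta\to0$ and then $s\to0$, we get $P^{n-1}\cdot Z\to0$.

These intersection numbers do not change if we replace $V$ by a higher resolution. So we may assume that $P\equiv M'+Z'$, with $M'$ K\"ahler and $Z'\ge0$, and that all the divisors involved have simple normal crossings. Take $(1-\epsilon)P+\epsilon M'$ and $Z+\epsilon Z'$, with $\epsilon>0$ sufficiently small depending on $\delta$.
\end{proof}

\subsection{The Bochner argument}
\begin{proof}[Proof of Theorem \ref{t-forms}]
Replacing $\gamma$ by $\gamma+\omega/2$ and $\omega$ by $\omega/2$ does not change $D$. So we may assume that $\alpha$, $\gamma$ and $\omega$ are K\"ahler forms. It suffices to prove the following statement.
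\begin{equation}\label{e-star}
\text{If $D$ is big, then $\vol(D)\ge\omega^n$ and \eqref{e-forms} holds.}
\end{equation}
Indeed, apply \eqref{e-star} with $(1+\lambda)\omega$ in place of $\omega$. The continuous function $\lambda\mapsto\vol(D+\lambda\omega)$ on $[0,\infty)$ then takes no value in $(0,\omega^n)$. It is positive for $\lambda\gg0$, hence also for $\lambda=0$.

So assume that $D$ is big. Write $[\Delta^\pm]=\vartheta^\pm+dd^c\psi^\pm$, with $\vartheta^\pm$ smooth and $\psi^\pm\le0$. Choose a volume form $\Omega$ with $\Ric\Omega=\vartheta^+-\vartheta^-+\gamma-\alpha$, scaled so that
\[\mu=e^{\psi^--\psi^+}\Omega\]
is a probability measure. Its density is in $L^p$ for some $p>1$. Fix a smooth metric $h$ on $N$ with curvature form $\Theta$, and put $\chi=\Theta+\alpha+\vartheta^-+\omega\in D$. By the uniform Skoda integrability theorem and H\"older's inequality, there are $a,C>0$ such that
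\begin{equation}\label{e-skoda}
\int e^{-a\varphi}d\mu\le C\qquad\text{for all $\chi$-psh $\varphi$ with }\sup\varphi\ge0.
\end{equation}
Take $V_j,M_j,Z_j$ from Proposition \ref{p-fujita}, and put $R_j=K_{V_j/Y}$. We usually drop the index $j$, and we regard $\mu$ also as a measure on $V$. \emph{Constants denoted by $C$ are independent of $j$.}

\medskip\noindent\textbf{Step 1.} We choose a reference form. For a K\"ahler form $m\in M$ there is a function $\psi_Z$, unique up to a constant, with $\chi+dd^c\psi_Z=m+[Z]$.

\begin{claim}\label{c-ref}
We can choose $m$ and $\psi_Z$ so that $0\le\sup\psi_Z\le1$, and $\int e^{-a\varphi}d\mu\le C$ for all $m$-psh $\varphi$ with $\sup\varphi=0$.
\end{claim}
\begin{proof}
Start with any choice $m_0,\psi_0$. Let $f$ be the largest $m_0$-psh function with $f+\psi_0\le0$. It exists because $e^{\psi_0}$ is continuous, and it is bounded. By \cite{Dem92,BK07} there are smooth strictly $m_0$-psh functions $f_k$ decreasing to $f$. The open sets $\{f_k+\psi_0<1\}$ increase and cover $V$, so one of them equals $V$. For this $k$, put $m=m_0+dd^cf_k$ and $\psi_Z=\psi_0+f_k\le1$.

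Let $\varphi$ be $m$-psh with $\sup\varphi=0$, and let $c=\sup(\varphi+\psi_Z)$. Then $\varphi+f_k-c\le f\le f_k$, so $c\ge0$. The function $\varphi+\psi_Z$ descends to a $\chi$-psh function on $Y$, and $\varphi\ge(\varphi+\psi_Z)-1$. Now apply \eqref{e-skoda}. The case $\varphi=0$ gives $\sup\psi_Z\ge0$.
\end{proof}

\noindent\textbf{Step 2.} We construct a smooth metric $g\in M$. Let $\sum G_i$ be the simple normal crossings divisor of Proposition \ref{p-fujita}. Choose metrics on $\OO_V(G_i)$, with curvature forms $\vartheta_i$, for which the canonical sections satisfy $|s_i|\le1$. Each of $\psi^\pm$ and $\psi_Z$ is a smooth function plus a nonnegative combination of the $\log|s_i|^2$. Also, $\mu$ is a smooth volume form times $\prod|s_i|^{-2d_i}$, where $\sum d_iG_i=\Delta-R$ and $d_i<1$.

Replacing each $|s_i|^2$ by $|s_i|^2+\epsilon$, we get smooth functions $\psi^\pm_\epsilon\ge\psi^\pm$ and $\psi_{Z,\epsilon}\ge\psi_Z$. After normalizing, we also get a smooth probability measure $\mu_\epsilon$. For fixed $j$, we have $\mu_\epsilon\to\mu$ in $L^{p}(V)$ for some $p>1$. For $G=\sum c_iG_i$ put
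\[G_\epsilon=\sum c_i\bigl(\vartheta_i+dd^c\log(|s_i|^2+\epsilon)\bigr).\]
The form in parentheses is at least $\frac{\epsilon}{|s_i|^2+\epsilon}\vartheta_i$. So there is a constant $b_j>0$ such that
\[Z_\epsilon,\ R_\epsilon,\ \Delta^\pm_\epsilon\ \ge\ -\rho m,\qquad\text{where }\rho=b_j\sum_i\frac\epsilon{|s_i|^2+\epsilon}.\]
Let $\varphi=\varphi_{\mu_\epsilon}$ and $g=m+dd^c\varphi$. Then $g$ is a K\"ahler form, $g^n=M^n\cdot\mu_\epsilon$, and
\begin{equation}\label{e-ric}
\Ric g=\Delta^+_\epsilon-\Delta^-_\epsilon-R_\epsilon+\gamma-\alpha.
\end{equation}

\begin{claim}\label{c-eps}
If $\epsilon=\epsilon_j$ is small enough, then the following hold.
\begin{enumerate}
\item[(a)] $\|\mu_\epsilon-\mu\|_{L^1}\le1/j$, $\psi^-_\epsilon\le1$, and $\mu\{\psi_{Z,\epsilon}>\psi_Z+1\}\le1/j$.
\item[(b)] $\varphi_{F\mu_\epsilon}\ge-C$ for every smooth $F$ with $0<F\le j$, $\int Fd\mu_\epsilon=1$ and $\int F^2d\mu_\epsilon\le4$. In particular $-C\le\varphi\le0$.
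\item[(c)] $\int\rho\,m\wedge g^{n-1}\le1/j$.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) is clear. For (b), put $F'=F/\int Fd\mu$. As $\epsilon\to0$ we have $\|F\mu_\epsilon-F'\mu\|_{L^1}\to0$ and eventually $\int F'^2d\mu\le5$, uniformly in $F$. By Claim \ref{c-ref} and Theorem \ref{t-MA}(3), $\varphi_{F'\mu}\ge-C$. By Theorem \ref{t-MA}(2), $|\varphi_{F\mu_\epsilon}-\varphi_{F'\mu}|\le1$ for small $\epsilon$, uniformly in $F$.

For (c), keep $j$ fixed. Since $\varphi$ is bounded independently of $\epsilon$, the Chern--Levine--Nirenberg inequality bounds $\int(-\sum\log|s_i|^2)\,m\wedge g^{n-1}$ independently of $\epsilon$. So $m\wedge g^{n-1}$ has uniformly small mass on small neighborhoods of $\bigcup G_i$. The function $\rho$ is uniformly bounded, and it tends to zero uniformly outside any such neighborhood.
\end{proof}

\noindent\textbf{Step 3.} We apply the Bochner formula, with $\epsilon=\epsilon_j$ from now on. Give the pull-back of $N$ the smooth metric $h'=h\,e^{-\varphi-\psi_{Z,\epsilon}+\psi^-_\epsilon}$. Its curvature form is
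\[\Theta'=g+Z_\epsilon-\Delta^-_\epsilon-\alpha-\omega.\]
The form $S=\Delta^-_\epsilon+R_\epsilon+\alpha+2\rho m$ is semipositive, and $\Ric g\ge-S$ by \eqref{e-ric}. The eigenvalues of the mean curvature of $\Omega^q_V$ are sums of $q$ eigenvalues of $-\Ric g$, so they are at most $\tr_gS$. Hence the mean curvature of $\Omega_V^q\otimes N$ is at most $\tr_g(\Theta'+S)$. Put
\[u=\log|\theta|^2_{g,h'},\qquad e=\tr_g(Z_\epsilon+R_\epsilon+2\rho m)\ge0,\qquad\square=\tr_gdd^c.\]
Since $\theta$ is holomorphic, we obtain, in the sense of distributions,
\begin{equation}\label{e-bochner}
\square u\ge-n-e+\tr_g\omega.
\end{equation}
By Proposition \ref{p-fujita} and Claim \ref{c-eps}(c),
\begin{equation}\label{e-error}
\int e\,d\mu_\epsilon\le\frac n{M^n}\Bigl(M^{n-1}\cdot(Z+R)+\frac2j\Bigr)\longrightarrow0\qquad(j\to\infty).
\end{equation}
Integrating \eqref{e-bochner} against $g^n$ gives $(1+o(1))M^n\ge M^{n-1}\cdot\omega\ge(M^n)^{(n-1)/n}(\omega^n)^{1/n}$. Therefore $\vol(D)\ge\omega^n$.

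\medskip\noindent\textbf{Step 4.} We bound $u=u_j$ from above outside a small set. Put
\[\tau(s)=\limsup_{j\to\infty}\mu\{u_j\ge s\}.\]
By Claim \ref{c-eps}(a), we may replace $\mu$ by $\mu_\epsilon$ in this definition.

\begin{claim}\label{c-giorgi}
We have $\tau(s_\infty)=0$ for some $s_\infty\in\R$.
\end{claim}
\begin{proof}
Since $|\theta|^2_{g,h}\le C(\tr_g\omega)^q$, we have $u\le C+q\log(1+\tr_g\omega)-\psi_Z$. Moreover $\int\tr_g\omega\,d\mu_\epsilon\le C$ by Step 3, and $\int e^{-a\psi_Z}d\mu\le C$ by \eqref{e-skoda}. So $\tau(s)\to0$ as $s\to\infty$.

Fix $s$ and a number $\tau'$ with $\tau(s)<\tau'<4^{-n-1}$. For $j\gg0$, the closed set $U=\{u\ge s\}$ satisfies $\mu_\epsilon(U)<\tau'$. Choose a smooth function $0\le\zeta\le1$ with $\zeta=1$ on $U$ and $\int\zeta\,d\mu_\epsilon\le\tau'$. Let $F$ be the multiple of $1+\zeta/\sqrt{\tau'}$ with $\int Fd\mu_\epsilon=1$. Then $F\ge(4\tau')^{-1/2}$ on $U$, and $F$ satisfies the conditions of Claim \ref{c-eps}(b) for $j\gg0$. Subtracting a constant from $\varphi_{F\mu_\epsilon}-\varphi$, we get a smooth function $\psi$ with
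\[-C\le\psi\le0,\qquad g+dd^c\psi>0,\qquad(g+dd^c\psi)^n=Fg^n,\]
where $C$ is independent of $s$ and $\tau'$. By the inequality of arithmetic and geometric means, $n+\square\psi\ge n(4\tau')^{-1/2n}$ on $U$. As $(4\tau')^{-1/2n}\ge2$, this gives $\square\psi\ge\frac n2(4\tau')^{-1/2n}$ on $U$.

The Lipschitz function $w=\max(u-s,0)$ is supported on $U$, and $\square w\ge-(n+e)\mathbf 1_U$ by \eqref{e-bochner}. Thus
\[\frac n2(4\tau')^{-1/2n}\int w\,d\mu_\epsilon\le\int w\,\square\psi\,d\mu_\epsilon=\int\psi\,\square w\,d\mu_\epsilon\le C\Bigl(n\tau'+\int e\,d\mu_\epsilon\Bigr).\]
Let $j\to\infty$, using \eqref{e-error}, and then let $\tau'\to\tau(s)$. We find
\[r\,\tau(s+r)\le C\,\tau(s)^{1+1/2n}\qquad\text{for all }r>0\text{ and }s\gg0.\]
Take $s_0\gg0$ and $s_{k+1}=s_k+2C\tau(s_k)^{1/2n}$. Then $\tau(s_{k+1})\le\tau(s_k)/2$. So the $s_k$ increase to a finite limit $s_\infty$, and $\tau(s_\infty)=0$.
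\end{proof}

\noindent\textbf{Step 5.} We pass to the limit. Let $\varphi_{\min}$ be the largest nonpositive $\chi$-psh function, so that $\psi_Z\le\varphi_{\min}+1$. By Claims \ref{c-eps} and \ref{c-giorgi}, there are sets $\Sigma_j$ with $\mu(\Sigma_j)\to1$ on which
\begin{equation}\label{e-point}
|\theta|^2_{g_j,h}\,e^{\psi^--\varphi_{\min}}\le C.
\end{equation}
Let $E$ be a smooth prime divisor on a resolution $Y'\to Y$, and let $0<\kappa<1$. Let $\omega_\kappa=\omega'+c\,dd^c|s_E|^{2\kappa}$, where $\omega'$ is a K\"ahler form on $Y'$ and $0<c\ll1$. This is a K\"ahler current with bounded potentials, smooth off $E$. Near a point of $E=\{z=0\}$ it is comparable to $\omega'+|z|^{2\kappa-2}\sqrt{-1}\,dz\wedge d\bar z$. Diagonalizing $g_j$ with respect to $\omega_\kappa$, we see that on a dense Zariski open set
\[|\theta|^2_{\omega_\kappa,h}\,\omega_\kappa^n\le C\,|\theta|^2_{g_j,h}\;g_j^q\wedge\omega_\kappa^{n-q}.\]
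The mass of $g_j^q\wedge\omega_\kappa^{n-q}$ is at most $M_j^q\cdot\omega'^{\,n-q}\le H^q\cdot\omega'^{\,n-q}$, where $H$ is a fixed K\"ahler class with $H-D$ K\"ahler. Along a subsequence, $\mathbf 1_{\Sigma_j}\to1$ almost everywhere. So \eqref{e-point} and Fatou's lemma give
\[\int_{Y'}|\theta|^2_{\omega_\kappa,h}\,e^{\psi^--\varphi_{\min}}\,\omega_\kappa^n<\infty.\]
Near a general point of $E$, the $\omega_\kappa$-norm of $dz/z$ is bounded below, so $|\theta|^2_{\omega_\kappa,h}\ge C^{-1}|z|^{2v_E(\theta)}$. Hence the integrand is at least a smooth volume form times
\[|z|^{2(v_E(\theta)+\ord_E\Delta^--\sigma_E(D)+\kappa-1)}.\]
Therefore $\sigma_E(D)<v_E(\theta)+\ord_E\Delta^-+\kappa$. Letting $\kappa\to0$ completes the proof of \eqref{e-star}.
\end{proof}

\section{The transcendental base-point-free theorem}\label{s-bpf}
\begin{proof}[Proof of Theorem \ref{t-comp}]
By Lemma \ref{l-pert}(1), we may assume that $\bbeta_Y=\eeta_Y+\omega$ for a K\"ahler class $\omega$ on a resolution $Y\to X$, provided that we now find a pair with log discrepancies at least $A_\A$. Write $N=N_Y$ and $\theta=\theta_Y$, and let $\alpha$ be the pull-back of $K_\A$, so that
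\[\alpha\equiv K_Y+tN+B_Y+\eeta_Y+\omega.\]
Call a class $\xi$ on $Y$ \emph{adjoint} if $\xi\equiv K_{Y_1}+\Delta_1+\gamma_1$ on some resolution $Y_1\to Y$, where $\gamma_1$ is nef, $(Y_1,\Delta_1)$ is sub-klt, and $\Delta_1^-$ is exceptional over $X$. Passing to a higher resolution, we may always assume that $\Delta_1$ has simple normal crossings support.

\begin{claim}\label{c-decomp}
If $\xi$ is nef and adjoint, then on some resolution $Y'\to Y$ we can write
\[N+\xi+\omega\equiv G+P,\]
where $P$ is nef, $G^-$ is exceptional over $X$, and $\ord_E(G)\le v_E(\theta)$ for every $E$.
\end{claim}
\begin{proof}
Let $\pi:Y_1\to Y$ and $\Delta_1$ be as above. The divisor $\Gamma=\pi_*\Delta_1^-$ is effective and exceptional over $X$. Choose a $\pi$-exceptional $F\ge0$ such that $\pi^*\omega-F$ is K\"ahler, and let $0<\epsilon<1/2$. By Theorem \ref{t-forms} there is a positive current
\[T\in\pi^*(N+\xi+\epsilon\omega)+\Delta_1^--\epsilon F\qquad\text{with}\qquad\ord_E(T)\le v_E(\theta)+\ord_E(\Delta^-_1)\]
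for all $E$. The positive current $\pi_*T$ lies in $N+\xi+\Gamma+\epsilon\omega$. The difference $\pi^*\pi_*T-T$ is a $\pi$-exceptional $\R$-divisor. Such a divisor is determined by its class, so it equals $\pi^*\Gamma-\Delta_1^-+\epsilon F$. Hence $\ord_E(\pi_*T)\le v_E(\theta)+\ord_E(\Gamma+\epsilon F)$. It follows that $D=N+\xi+\Gamma+\omega/2$ is big, and letting $\epsilon\to0$ we get
\[\sigma_E(D)\le v_E(\theta)+\ord_E(\Gamma).\]
By Demailly's regularization \cite{Dem92}, the class $D+\omega/2$ contains a positive current with analytic singularities that is less singular than a current with minimal singularities in $D$. Resolving its singularities, we get $D+\omega/2\equiv G'+P$, with $P$ nef, $G'\ge0$ and $\ord_E(G')\le\sigma_E(D)$ for all $E$. Take $G=G'-\Gamma$.
\end{proof}

In the situation of the claim we have
\begin{equation}\label{e-iter}
\alpha+t\xi\equiv K_{Y'}+\Delta'+\bigl(tP+(1-t)\omega+\eeta_Y\bigr),\qquad\text{where }\Delta'=B_Y-K_{Y'/Y}+tG.
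\end{equation}
The negative part of $\Delta'$ is exceptional over $X$. By \eqref{e-disc},
\[A_{Y'}(E)-\ord_E(\Delta')=A_Y(E)-\ord_E(B_Y)-t\ord_E(G)\ge A_\A(E)>0.\]
So $\alpha+t\xi$ is again nef and adjoint.

Let $\xi_0$ be a K\"ahler class on $Y$ such that $\xi_0-K_Y$ is nef, and put $\xi_{k+1}=\alpha+t\xi_k$. By induction every $\xi_k$ is nef and adjoint. Since $\xi_k\to\alpha/(1-t)$, for $k\gg0$ the class
\[\omega'=(1-t)\omega+\frac\alpha{1-t}-\xi_{k+1}\]
is K\"ahler on $Y$. Now \eqref{e-iter} for $\xi=\xi_k$ gives
\[\frac\alpha{1-t}\equiv K_{Y'}+\Delta'+(tP+\omega')+\eeta_Y.\]
We let $\Delta$ be the push-forward of $\Delta'$ to $X$, and $\ggamma$ the nef and big b-class defined by $tP+\omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-bpf}]
Choose a K\"ahler class $\omega$ such that $K_\A+\omega$ is nef. Theorem \ref{t-comp}, applied to $\A+\omega$ with $\eeta=0$, shows that $X$ is of klt type. Now let $K_\A$ be nef. By Lemma \ref{l-pert}(2) we may assume that $B+\bbeta_X$ is modified big. Then apply Theorem \ref{t-comp} with $\eeta=0$, followed by Theorem \ref{t-HX}(3).
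\end{proof}

\section{Existence of log terminal models}\label{s-mmp}
In this section we prove Theorem \ref{t-scaling}. Put $\alpha=K_\A$. Fix a resolution $Y\to X$ and $\epsilon>0$ with $A_\A\ge2\epsilon A_Y$.

\subsection{Running the minimal model program with scaling}
Let $X_0=X$ and $\lambda_0=1$. Suppose that birational steps $X_0\dashrightarrow\cdots\dashrightarrow X_i$ have been constructed, and that $\alpha_i+\lambda_i\omega_i$ is nef, where $\alpha_i$ and $\omega_i$ are the push-forwards of $\alpha$ and $\omega$. Put
\[\lambda_{i+1}=\min\{\lambda\ge0:\ \alpha_i+\lambda\omega_i\text{ is nef}\}.\]
If $\lambda_{i+1}=0$, the program stops. Otherwise the next step contracts, and if necessary flips, an extremal ray $R_i$ with $(\alpha_i+\lambda_{i+1}\omega_i)\cdot R_i=0>\alpha_i\cdot R_i$.

On a common resolution we have $\alpha_j\equiv\alpha_{j+1}+G_j$, where $G_j\ge0$ is exceptional over $X_{j+1}$. Since the $j$th step is trivial for $\alpha_j+\lambda_{j+1}\omega_j$, we get
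\begin{equation}\label{e-steps}
\alpha+\lambda\omega\equiv\alpha_i+\lambda\omega_i+\sum_{j<i}\Bigl(1-\frac\lambda{\lambda_{j+1}}\Bigr)G_j.
\end{equation}
In particular $X\dashrightarrow X_i$ is $(\alpha+\lambda\omega)$-non-positive for $0\le\lambda\le\lambda_i$.

\begin{proposition}\label{p-run}
Assume that $\lambda=\lambda_{i+1}>0$.
\begin{enumerate}
\item There is a gklt pair on $X_i$ with class $(\alpha_i+\lambda\omega_i)/(1-t)$ and log discrepancies at least $\epsilon A_Y$. In particular $A_{X_i}\ge\epsilon A_Y$.
\item A ray $R_i$ as above exists, and for every such ray the next step exists. If it is birational, then $X_{i+1}$ is K\"ahler and strongly $\Q$-factorial.
\item Only finitely many steps have scaling number greater than $\lambda'=\frac{1+t}2\lambda$.
\end{enumerate}
Consequently, if the program is infinite, then $\lambda_i\to0$ and $\alpha$ is pseudo-effective.
\end{proposition}
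\begin{proof}
By \eqref{e-push}, the push-forward of $\A+\lambda\omega$ to $X_i$ has log discrepancies at least $2\epsilon A_Y$. Apply Theorem \ref{t-comp} to it, with $\eeta=\frac\lambda2\overline\omega$ and $\bbeta'=\bbeta+\frac\lambda2\overline\omega$. We obtain a gklt pair $(X_i,\Delta+\ggamma+\eeta)$ as in (1). The bound on $A_{X_i}$ follows from the negativity lemma.

By the negativity lemma again, $(X_i,\Delta+\ggamma)$ is gklt. Its generalized boundary is big, and
\[K_{X_i}+\Delta+\ggamma_{X_i}\equiv\frac{\alpha_i+\lambda\omega_i}{1-t}-\frac\lambda2\omega_i=\frac{\alpha_i+\lambda'\omega_i}{1-t}.\]
By Theorem \ref{t-HX}(2), there are finitely many $(\alpha_i+\lambda'\omega_i)$-negative extremal rays. By the minimality of $\lambda$, the class $\alpha_i+\lambda\omega_i$ vanishes on one of them, and this ray is $\alpha_i$-negative. Conversely, every admissible $R_i$ is $(K_{X_i}+\Delta+\ggamma_{X_i})$-negative. So (2) follows from Theorem \ref{t-HX}(4).

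As long as the scaling numbers exceed $\lambda'$, the steps starting from $X_i$ form a $(K_{X_i}+\Delta+\ggamma_{X_i})$-MMP with scaling of the modified K\"ahler class $\frac\lambda2\omega_i$. So (3) follows from Theorem \ref{t-HX}(5). The last assertion follows from (3) and \eqref{e-steps}.
\end{proof}

\subsection{The big case}
\begin{proof}[Proof of Theorem \ref{t-scaling} in cases (1) and (2)]
By Proposition \ref{p-run}, the program can be run, and it terminates if $\alpha$ is not pseudo-effective. In case (2), by Lemma \ref{l-pert} and after rescaling $\alpha$ and $\omega$, we may assume that $\bbeta$ is given by a K\"ahler class on a resolution. Then $\A=\A'+\delta\omega$ for some $\delta>0$ and some uniformly klt structure $\A'$. The given program is also a $K_{\A'}$-MMP with scaling of $(1+\delta)\omega$, with scaling numbers $(\lambda_i+\delta)/(1+\delta)$. These do not tend to zero, so the program is finite by Proposition \ref{p-run}.
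\end{proof}

\subsection{The non big case}\label{ss-nonbig}
Assume that $\alpha\in H^2(X,\Q)$, and suppose that the program is infinite. Then $\lambda_i\to0$. We follow the strategy of \cite{OAI26,HW26}. In particular, Claims \ref{c-unif} and \ref{c-index} adapt the arguments of \cite[\S3, \S5]{HW26}. What makes them apply to $K_\A$ is Proposition \ref{p-run}(1).

Put $e_i(E)=\sum_{j<i}\ord_E(G_j)$ and $\sigma(E)=\lim_i\sigma_E(\alpha+\lambda_i\omega)$. The latter is the minimal multiplicity of the pseudo-effective class $\alpha$ along $E$. On a given resolution it is positive for only finitely many prime divisors \cite{Bou04}.

\begin{claim}\label{c-unif}
For every $s>0$ there is an index $i(s)$ such that $0\le\sigma-e_i\le A_Y/s$ for all $i\ge i(s)$.
\end{claim}
\begin{proof}
By \eqref{e-exc} and \eqref{e-steps}, for $0<\lambda\le\lambda_i$ we have
\[\sigma_E(\alpha+\lambda\omega)\ge\sum_{j<i}(1-\lambda/\lambda_{j+1})\ord_E(G_j),\]
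with equality for $\lambda=\lambda_i$. Hence $\sigma_E(\alpha+\lambda_i\omega)\le e_i(E)\le\sigma(E)$.

Represent $\alpha$ and $\omega$ by smooth forms on $Y$, with $\omega\ge0$. Let $u_i$ be the largest nonpositive $(\alpha+\lambda_i\omega)$-psh function. The $u_i$ decrease, so by Theorem \ref{t-dcc} the ideal $\mathcal J(su_i)=\mathcal I_s$ is constant for $i\ge i(s)$. For such $i$, the standard estimates for multiplier ideals \cite[\S5]{BFJ08} give
\[\ord_E(\mathcal I_s)\le s\,\sigma_E(\alpha+\lambda_i\omega)\le\ord_E(\mathcal I_s)+A_Y(E).\]
The upper bound passes to the limit $s\,\sigma(E)$, and the claim follows.
\end{proof}

Since $X$ has rational singularities, the exponential sequence gives a line bundle $L$ with $c_1(L)=d\alpha$ for some integer $d>0$. Let $L_i$ be its reflexive transform on $X_i$. This is a $\Q$-line bundle, because $X_i$ is strongly $\Q$-factorial. On a common resolution, $L$ and $L_i$ differ by a $\Q$-divisor that is exceptional over $X_i$. By the negativity lemma this divisor is $d\sum_{j<i}G_j$. Therefore $c_1(L_i)=d\alpha_i$. Since $L$ is a line bundle, we also get
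\begin{equation}\label{e-cong}
v(L_i)\equiv-d\,e_i(v)\pmod\Z
\end{equation}
for every integral valuation $v$ centered at a point of $X_i$.

\begin{claim}\label{c-index}
The Cartier indices of the $L_i$ are bounded.
\end{claim}
\begin{proof}
Choose a tower of resolutions $Y=W_0\leftarrow W_1\leftarrow\cdots$ such that $W_k$ dominates $X_k$. Let $\mathcal Q_k$ be the finite set of prime divisors $Q\subset W_k$ that are exceptional over $X$ or satisfy $\sigma(Q)>0$. Choose a real number $a$ outside the countable $\Q$-vector space spanned by $1$ and the numbers $\sigma(Q)$, for $Q\in\bigcup_k\mathcal Q_k$.

Suppose that $L_{i_j}$ has index $r_j\to\infty$ at some point of $X_{i_j}$. Then $i_j\to\infty$. Apply Theorem \ref{t-index} with $a_j=\lfloor r_ja\rfloor/r_j$. By Proposition \ref{p-run}(1) and \eqref{e-cong}, along a subsequence we obtain integral valuations $v_j$ with
\begin{equation}\label{e-val}
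A_Y(v_j)\le C\qquad\text{and}\qquad d\,e_{i_j}(v_j)\equiv-\ell a_j\pmod\Z.
\end{equation}
For each $Q\in\mathcal Q_k$, the nonnegative integers $v_j(Q)$ are bounded, by \eqref{e-lct}. Passing to a diagonal subsequence, we may assume that for every $k$ and $Q\in\mathcal Q_k$ they are eventually constant, equal to $c_k(Q)$ say. The integers $\lim_jv_j(K_{W_k/Y})$ are nondecreasing in $k$ and at most $C$. So they are constant for $k\ge k_0$. It follows that $c_k(Q)=0$ whenever $k\ge k_0$ and $Q\subset W_k$ is exceptional over $W_{k_0}$.

For $k\ge k_0$, the divisor $G_0+\cdots+G_{k-1}$ on $W_k$ is the pull-back of $\sum_{Q\in\mathcal Q_{k_0}}e_k(Q)Q$ plus a divisor exceptional over $W_{k_0}$. Hence
\[\lim_je_k(v_j)=\sum_{Q\in\mathcal Q_{k_0}}c_{k_0}(Q)\,e_k(Q).\]
By Claim \ref{c-unif}, $|e_{i_j}(v_j)-e_k(v_j)|\le C/s$ when $k,i_j\ge i(s)$. Letting $j$, $k$ and $s$ tend to infinity in this order, we get $e_{i_j}(v_j)\to\sum c_{k_0}(Q)\sigma(Q)$. Then \eqref{e-val} gives $\ell a+d\sum c_{k_0}(Q)\sigma(Q)\in\Z$, contrary to the choice of $a$.
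\end{proof}

\begin{proof}[Proof of Theorem \ref{t-scaling} in case (3)]
By Claim \ref{c-index}, after replacing $L$ by a power we may assume that every $L_i$ is a line bundle. By Claim \ref{c-unif} we can fix $i$ such that
\[nd\,\ord_E(G_i)<\epsilon A_Y(E)\qquad\text{for all }E.\]
Let $f:X_i\to Z$ be the contraction of $R_i$. Over $Z$, the class of $L_i^{-1}$ is equivalent to a K\"ahler class. So $f$ is projective and $L_i^{-1}$ is $f$-ample \cite[Lemma 2.39]{HX26}.

Consider the pair of Proposition \ref{p-run}(1). On a sufficiently high log resolution $W$ dominating $X_i$ and $X_{i+1}$, write it as $K_W+\Delta_W+\gamma_W\equiv_Z0$, with $\gamma_W$ nef. For $1\le m\le n$, the divisor $\Gamma_m=\Delta_W+mdG_i$ has coefficients $<1$, and its negative part is exceptional over $X_i$. Thus $-\lfloor\Gamma_m\rfloor$ is effective and exceptional over $X_i$. Moreover
\[mL_i-\lfloor\Gamma_m\rfloor-(K_W+\{\Gamma_m\})\equiv_Z\gamma_W+md\,\alpha_{i+1}\]
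is nef over $Z$, and it is big over $Z$ because $W\to Z$ is birational. We apply Kawamata--Viehweg vanishing \cite[Theorem 3.7]{Nak87} over $X_i$ and over $Z$. The Leray spectral sequence gives
\[R^kf_*L_i^{m}=0\qquad\text{for }k>0,\ 1\le m\le n.\]

We conclude with a Hilbert polynomial argument, as in \cite{Kaw91}. Let $F$ be an irreducible component of a fiber of $f$, of the largest possible dimension $k$. Then $1\le k\le n-1$. The functor $R^{k+1}f_*$ vanishes on coherent sheaves, so $H^k(F,L_i^m)=0$ for $1\le m\le n$. Let $\widetilde F\to F$ be a resolution. The push-forward of $\omega_{\widetilde F}$ embeds in the dualizing sheaf of $F$, so by duality $H^0(\widetilde F,\omega_{\widetilde F}\otimes L_i^{-m})=0$. Since $L_i^{-1}$ is nef and big on $\widetilde F$, the higher cohomology vanishes too. Thus $\chi(\widetilde F,\omega_{\widetilde F}\otimes L_i^{-m})$ is a polynomial in $m$ of degree $k<n$ with $n$ distinct zeros. This is a contradiction.
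\end{proof}

\section{Applications}\label{s-app}
\begin{proof}[Proof of Theorem \ref{t-main}]
By Theorems \ref{t-bpf} and \ref{t-HX}(1), we may replace $X$ by a small strongly $\Q$-factorial modification. By Theorem \ref{t-scaling}, the MMP with scaling of a large K\"ahler class terminates. It ends with a Mori fiber space if $K_\A$ is not pseudo-effective, and with a log terminal model otherwise. In case (2) this model is good, by \eqref{e-push} and Theorem \ref{t-bpf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-lc}]
Put $\alpha=K_\A$. Part (2) and the first half of (4) follow from Lemma \ref{l-unif}(2) and Theorems \ref{t-bpf} and \ref{t-main}. For the second half of (4), we may assume that $X$ is strongly $\Q$-factorial, and we choose a K\"ahler class $\omega$ such that $\alpha+\omega$ is not pseudo-effective. By Lemma \ref{l-unif}(2) and Theorem \ref{t-scaling}, the $(\alpha+\omega)$-MMP with scaling of a multiple of $\omega$ ends with a Mori fiber space. All its rays are $\omega$-positive, hence $\alpha$-negative.

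For (1) and (3), we first consider an extremal ray $R$ with the following property.
\begin{equation}\label{e-face}
\text{There is a K\"ahler class $\omega'$ such that $\alpha+\omega'$ is nef and }(\alpha+\omega')\cdot R=0.
\end{equation}
Let $0<s<1$. By Lemma \ref{l-unif}(2), $\alpha+(1-s)\omega'=K_{\A'}$, where $\A'$ is uniformly klt with big nef part and parameter $t'<1$. Apply Theorem \ref{t-comp} to $\A'+s\omega'$, with $\eeta=s\overline{\omega'}$. We get a gklt pair with
\[K_X+\Delta+\ggamma_X\equiv\frac{\alpha+\omega'}{1-t'}-s\omega'.\]
So $R$ is negative for a gklt pair. By Theorem \ref{t-HX}(2), it is spanned by a rational curve $C$ with $-\alpha\cdot C=\omega'\cdot C\le2n/s$. Curves of bounded degree have finitely many classes, by Bishop's theorem. Letting $s\to1$, we may therefore assume that $-\alpha\cdot C\le2n$.

Let $\mathcal V$ be the sum of $\NA(X)_{\alpha\ge0}$ and all rays spanned by rational curves $C$ with $0<-\alpha\cdot C\le2n$. If such a curve is $(\alpha+\omega)$-negative, then $\omega\cdot C<2n$. So for every K\"ahler class $\omega$, only finitely many of these rays are $(\alpha+\omega)$-negative. It follows that $\mathcal V$ is closed.

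Suppose that $\mathcal V\ne\NA(X)$. Then there is a nef class $\xi$ that is positive on $\mathcal V\setminus\{0\}$ and vanishes on some extremal ray $R$. For $m\gg0$, the class $\omega'=m\xi-\alpha$ is positive on $\NA(X)\setminus\{0\}$, hence K\"ahler. So $R$ satisfies \eqref{e-face}, and $R\subset\mathcal V$, a contradiction. This proves (1).

By (1), every $\alpha$-negative extremal ray has a nef supporting class $\xi$. As we just saw, it then satisfies \eqref{e-face}, so it is negative for a gklt pair. Now (3) follows from Theorem \ref{t-HX}(4).
\end{proof}

The next corollary extends \cite[Corollary 7.5]{HX26} in the K\"ahler case.

\begin{corollary}
Let $\A$ be as in Theorem \ref{t-main}, with $K_\A\equiv0$ and $B+\bbeta_X$ modified big. Then $X$ is rationally connected.
\end{corollary}
\begin{proof}
By Theorem \ref{t-comp} there is a gklt pair with $K_X+\Delta+\ggamma_X\equiv0$ and $\ggamma$ big. So \cite[Corollary 7.5]{HX26} applies.
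\end{proof}

Finally, on minimal manifolds Theorem \ref{t-forms} refines the pseudo-effectivity theorem of Campana and P\u aun \cite{CP19}, with no assumption on the singularities of the foliation.

\begin{corollary}
Let $\FF$ be a foliation on a compact K\"ahler manifold $Y$ with $K_Y$ nef. Then $K_\FF$ is pseudo-effective. The negative part of its Boucksom--Zariski decomposition is supported on invariant divisors and has coefficients at most $1$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{t-forms} to $\theta_Y$ with $\Delta=0$ and $\gamma=0$, and let $\omega\to0$.
\end{proof}

\end{document}
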